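\documentclass{amsart}
\usepackage{amsmath,amssymb,enumerate}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\Sch}{\mathcal{C}}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\rank}{rank}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{lem}[Thm]{Lemma}
\newtheorem{prop}[Thm]{Proposition}
\newtheorem{cor}[Thm]{Corollary}

\title[Kwapie\'{n}'s theorem in noncommutative $L_p$-spaces]{Kwapie\'{n}'s theorem in noncommutative $L_p$-spaces and the Pearcy--Topping problem for Schatten classes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
By a theorem of Kwapie\'{n}, a bounded mean zero function on $[0,1]$ is a single coboundary $g\circ T-g$ with bounded $g$. The analogous statement in $L_p[0,1]$, $p<\infty$, is false. We show that over a ${\rm II}_1$ factor every trace zero operator in $L_p$ has the form $ugu^{-1}-g$, with $g\in L_p$ and $u$ bounded and boundedly invertible, if and only if $p>2$. For compact operators we show that every element of the Schatten class $\Sch_p$, $p>2$, is a single commutator of two elements of $\Sch_{2p}$. This settles the remaining range of a problem posed by Pearcy and Topping in 1971. Both results follow from pointwise estimates for singular values, which also apply to general symmetric spaces and ideals.
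\end{abstract}
\maketitle

\section*{Introduction}

The operator form of the coboundary equation $f=g\circ T-g$ is $f=ugu^{-1}-g$. Our first result determines the noncommutative $L_p$-spaces in which Kwapie\'{n}'s theorem on this equation remains true.

\begin{Thm}\label{MainII}
Let $\M$ be a ${\rm II}_1$ factor with tracial state $\tau$.
\begin{enumerate}[(i)]
\item Let $2<p\le\infty$, and let $f\in L_p(\M)$ satisfy $\tau(f)=0$. Then $f=ugu^{-1}-g$ for some invertible $u\in\M$ with $\|u\|\|u^{-1}\|\le3$ and some $g\in L_p(\M)$ with $\|g\|_p\le C_p\|f\|_p$.
\item For $1\le p\le 2$ there is a self-adjoint $f\in L_p(\M)$ with $\tau(f)=0$ which is not of the form $ugu^{-1}-g$ with $u$ invertible in $\M$ and $g\in L_p(\M)$.
\end{enumerate}
\end{Thm}

Part (i) holds in every symmetric space whose lower Boyd index exceeds $2$ (Corollary \ref{Cor:Boyd}). We do not require $u$ to be unitary. Thus the theorem is a statement about single commutators $[a,g]=ag-ga$. Indeed, $ugu^{-1}-g=[u,gu^{-1}]$, and conversely
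\begin{equation}\label{eq:cob}
[a,g]=u(gu)u^{-1}-gu\qquad\text{for } \|a\|\le1,\quad u=2+a.
\end{equation}
For compact operators no trace condition is needed, and the singular values $\mu_n$ of both factors of the commutator can be controlled.

\begin{Thm}\label{MainI}
Let $T$ be a compact operator on a separable infinite-dimensional Hilbert space, and put
$$Q_n(T)=\Big(\frac1n\sum_{j=1}^n\mu_j(T)^2\Big)^{1/2}.$$
For every $\sigma\in[0,1]$ there are bounded operators $A,B$ such that
$$T=[A,B],\qquad \mu_n(A)\le C\,Q_n(T)^{\sigma},\qquad \mu_n(B)\le C\,Q_n(T)^{1-\sigma},\qquad n\ge1,$$
where $C$ is an absolute constant.
\end{Thm}

\begin{cor}\label{MainSchatten}
Let $0<p,q,r<\infty$ and $\frac1q+\frac1r=\frac1p$. Then $\Sch_p=\{[A,B]:A\in\Sch_q,\ B\in\Sch_r\}$ if and only if $p>2$.
\end{cor}

Kwapie\'{n}'s theorem was announced in \cite{Kwapien} and proved in full by Ber, Borst and Sukochev \cite{BBS}. Its interest for the theories of symmetric functionals and singular traces \cite{FigielKalton,LSZ} is that these functionals are the ones which vanish on coboundaries, respectively on commutators. The \emph{linear span} of the commutators in an ideal or a bimodule is well understood \cite{DFWW,DK}. Kwapie\'{n}'s theorem says more, namely that one term suffices, and this feature is lost for unbounded functions. For $f\in L_p[0,1]$ and ergodic $T$, the best integrability of $g$ that can be guaranteed is $L_{p-1}$; see \cite{Kwapien,AR}. Theorem \ref{MainII} shows that in a factor there is no loss when $p>2$.

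The case $p=\infty$ of Theorem \ref{MainII} is known. Wen, Fang and Yao \cite{WFY} proved that bounded trace zero elements of a ${\rm II}_1$ factor are single commutators. Wang \cite{Wang} obtained a uniform norm bound, following the solution by Shen, Wang and Zhi \cite{SWZ} of the corresponding problem for matrices from \cite{JOS}. At the other extreme, in the algebra of all affiliated operators even the identity is a commutator \cite{TW}. Our proofs do not use these results.

For compact operators the questions go back to Pearcy and Topping \cite{PT}; see the survey \cite{BPW}. They asked whether every compact operator is a commutator of compact operators, and whether, for $p>1$, every operator in $\Sch_p$ is a commutator of two operators in $\Sch_{2p}$. Anderson \cite{Anderson} represented a rank one projection, and more generally a compact operator vanishing on an infinite-dimensional reducing subspace, as a commutator of compact operators. His construction was studied for general ideals in \cite[Section 7]{DFWW}. Brown \cite{Brown} showed that the second question has a negative answer for $p\le2$, so the ``only if'' part of Corollary \ref{MainSchatten} is his. The first question was recently answered affirmatively by Liu \cite{Liu}, and Theorem \ref{MainI} contains this answer. We know of no earlier solution of the second question for $p>2$, and of no earlier version of Theorem \ref{MainII} for $p<\infty$.

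Let us indicate the two main steps. Anderson's construction needs a large subspace on which the operator vanishes, and a positive injective operator has none. We create such a subspace by a bounded similarity, and separate it from the rest of the space by a sequence of vectors on which the operator is extremely small. A resolvent estimate that depends only on singular values allows us to prescribe this smallness before the commutator is constructed. In a finite factor there is no room for the whole construction. There we truncate it, and find that an unbounded operator is a commutator modulo a \emph{bounded} one. The bounded error is then removed by a similarity.

The article is arranged as follows. Section \ref{Sec:Prelim} collects notation and tools. In Section \ref{Sec:Anderson} we adapt Anderson's construction to operator weights. Theorem \ref{MainI} is proved in Section \ref{Sec:Compact}. In Section \ref{Sec:Large} we treat operators in a ${\rm II}_1$ factor whose $L_1$-norm is large, and in Section \ref{Sec:Complete} we reduce Theorem \ref{MainII}(i) to this class. Section \ref{Sec:Sharp} contains the negative results for $p\le2$.

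Several ideas are borrowed. The division into operators of large and small $L_1$-norm comes from \cite{SWZ,Wang}, and the placement of spectra on a planar grid from \cite{JOS}. Prescribing a diagonal by a similarity goes back to \cite{BP,Fillmore}. The dimension count in Lemma \ref{Lem:Brown} follows \cite{Brown,AS}.

\section{Preliminaries}\label{Sec:Prelim}

Let $\M$ be a von Neumann algebra with a faithful normal semifinite trace $\tau$, and let $\|\cdot\|$ be the operator norm. For a $\tau$-measurable operator $x$ we denote by $l(x)$ its range projection and by
$$\mu(t;x)=\inf\{\lambda\ge0:\tau(\chi_{(\lambda,\infty)}(|x|))\le t\}$$
its singular value function. We use the standard properties of $\mu$ from \cite{FackKosaki}. In particular,
$$\mu(s+t;x+y)\le\mu(s;x)+\mu(t;y),\qquad \mu(t;axb)\le\|a\|\|b\|\mu(t;x),$$
and $x\mapsto\int_0^t\mu(s;x)\,ds$ is subadditive. If $e$ is a projection, then $\tau(l(xe))\le\tau(e)$. We put
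$$Q(t;x)=\Big(\frac1t\int_0^t\mu(s;x)^2\,ds\Big)^{1/2}.$$
This function is nonincreasing and dominates $\mu(t;x)$. Also $Q(t;x)\le\sqrt c\,Q(ct;x)$ for $c\ge1$.

For a bounded operator $T$ on a Hilbert space, $\mu_n(T)=\inf\{\|T-F\|:\rank F<n\}$. With the usual trace, $\mu(t;T)=\mu_n(T)$ for $n-1\le t<n$, and $Q(n;T)=Q_n(T)$. We shall need Horn's inequality $\prod_{j\le n}\mu_j(xy)\le\prod_{j\le n}\mu_j(x)\mu_j(y)$ (see \cite{GK}), the inequalities of Hardy and Carleman, and the convexity of the numerical range. The last fact implies that a trace zero matrix has zero diagonal in some orthonormal basis \cite{Fillmore}.

The following theorem is due to Fack and de la Harpe \cite{FH}.

\begin{Thm}\label{Thm:FH}
There is an absolute constant $C$ such that every element $y$ of a ${\rm II}_1$ factor with $\tau(y)=0$ can be written as $y=\sum_{j=1}^{10}[a_j,b_j]$, where $a_j,b_j$ belong to the factor, $\|a_j\|\le1$ and $\|b_j\|\le C\|y\|$.
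\end{Thm}

In the rest of this section $\M$ is a ${\rm II}_1$ factor and $\tau(1)=1$.

\begin{lem}\label{Lem:cut}
For measurable $f$ and $0<t\le1$ there is a projection $e$ with $\tau(e)=t$ and $\|f-efe\|\le2\mu(t/2;f)$.
\end{lem}
\begin{proof}
Put $\lambda=\mu(t/2;f)$. Let $e$ be a projection of trace $t$ which dominates $\chi_{(\lambda,\infty)}(|f|)$ and $\chi_{(\lambda,\infty)}(|f^*|)$. Both terms in $f-efe=f(1-e)+(1-e)fe$ have norm at most $\lambda$.
\end{proof}

Fix $0\le\theta<\frac12$ and put $C_0=(1-2\theta)^{-1/2}$. We call $\phi:(0,1]\to[1,\infty)$ \emph{admissible} if $\phi(1)=1$, $\phi$ is nonincreasing and $t^\theta\phi(t)$ is nondecreasing. For such $\phi$ set
$$\|x\|_\phi=\sup_{0<t\le1}\frac1{t\phi(t)}\int_0^t\mu(s;x)\,ds.$$
The operators with $\|x\|_\phi<\infty$ form a Banach space. We have $\|x\|_1\le\|x\|_\phi\le\|x\|$, $\|x^*\|_\phi=\|x\|_\phi$ and $\|axb\|_\phi\le\|a\|\|x\|_\phi\|b\|$. If $q\neq0$ is a projection, the subscript $q$ indicates a norm computed in $q\M q$ with respect to its \emph{normalized} trace.

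\begin{lem}\label{Lem:norms}
Let $\phi$ be admissible.
\begin{enumerate}[(a)]
\item We have $\mu(t;x)\le\|x\|_\phi\phi(t)$ and $Q(t;x)\le C_0\|x\|_\phi\phi(t)$. Conversely, $\mu(\cdot\,;x)\le c\phi$ implies $\|x\|_\phi\le2c$.
\item If $x=qxq$ and $\tau(q)=1/n$, then $\|x\|_{\phi,q}\le n^\theta\|x\|_\phi$.
\item If $q_1,\dots,q_n$ are orthogonal projections and $x_i=q_ix_iq_i$, then $\|\sum_i x_i\|_\phi\le2\max_i\|x_i\|_{\phi,q_i}$.
\end{enumerate}
\end{lem}
\begin{proof}
For $s\le t$ we have $\phi(s)\le(t/s)^\theta\phi(t)$. Integrating this inequality and its square gives (a). The singular value function of $x$ in $q\M q$ is $\mu(t/n;x)$, which gives (b). For (c), let $c$ be the maximum. By (a), the normalized distribution function of each $|x_i|$ is at most that of $c\phi$. Since $\sum_i\tau(q_i)\le1$, the same is true for $|\sum_ix_i|$, and (a) applies again.
\end{proof}

For each $n\ge2$ put $\rho_n=1/(16\sqrt n)$, and fix $z_1,\dots,z_n\in\CC$ with $|z_i|\le\frac34$ and $|z_i-z_j|\ge4\rho_n$ for $i\ne j$. Such points can be taken from the grid $\{(k+l\sqrt{-1})/(2m):0\le k,l<m\}$, where $m=\lceil\sqrt n\rceil$.

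\begin{lem}\label{Lem:Sylvester}
Let $q_1,\dots,q_n$ be projections with sum $1$, and let $a_i\in q_i\M q_i$ be contractions. Then $a=\sum_i(z_iq_i+\rho_na_i)$ is a contraction. For every $f$ with $\|f\|_\phi<\infty$ there is an $h$ such that
$$[a,h]=f-\sum_iq_ifq_i,\qquad\|h\|_\phi\le8n^{5/2}\|f\|_\phi.$$
\end{lem}
\begin{proof}
Clearly $\|a\|\le\frac34+\rho_n\le1$. On operators $x=q_ixq_j$ we have $[a,x]=(z_i-z_j)x+\rho_n(a_ix-xa_j)$. For $i\neq j$ the Neumann series inverts this map, and the inverse has norm at most $1/(2\rho_n)=8\sqrt n$ with respect to $\|\cdot\|_\phi$. Apply the inverse to $q_ifq_j$ and sum over $i\ne j$.
\end{proof}

\section{Anderson's construction with operator weights}\label{Sec:Anderson}

Let $K$ be a Hilbert space with orthonormal basis $(\xi_{ij})_{i,j\ge0}$, and let $P$ be the projection onto $\CC\xi_{00}$. Define $D\xi_{ij}=(i+j+1)^{-1}\xi_{ij}$. The eigenvalue $1/k$ of $D$ has multiplicity $k$. For $m\in\ZZ$ let $E_m$ be the projection onto the closed span of the vectors $\xi_{ij}$ with $i-j=m$.

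\subsection{The rank one projection}
The first lemma is a version of the construction in \cite{Anderson}.

\begin{lem}\label{Lem:pair}
For every $\sigma\in[0,1]$ there are operators $A_0,B_0$ on $K$ such that
$$[A_0,B_0]=P,\qquad A_0E_m=E_{m+1}A_0,\qquad B_0E_{m+1}=E_mB_0,$$
and each of $A_0D^{-\sigma}$, $D^{-\sigma}A_0$, $B_0D^{\sigma-1}$, $D^{\sigma-1}B_0$ extends to an operator of norm at most $4$.
\end{lem}
\begin{proof}
Writing $k=i+j+1$, put
$$p_{ij}=\frac{i+1}{k(k+1)},\qquad q_{ij}=\frac{j+1}{k(k+1)},\qquad G_{ij}=k^{-\sigma i-(1-\sigma)j},$$
and let $x_{ij}=G_{i+1,j}/G_{ij}$, $y_{ij}=G_{i,j+1}/G_{ij}$. Define
\begin{align*}
X\xi_{ij}&=x_{ij}\xi_{i+1,j},& X'\xi_{i+1,j}&=(p_{ij}/x_{ij})\,\xi_{ij},& X'\xi_{0j}&=0,\\
Y\xi_{ij}&=y_{ij}\xi_{i,j+1},& Y'\xi_{i,j+1}&=(q_{ij}/y_{ij})\,\xi_{ij},& Y'\xi_{i0}&=0.
\end{align*}
Clearly $XY=YX$. Since $p_{ij}q_{i+1,j}=q_{ij}p_{i,j+1}$, we also have $X'Y'=Y'X'$. Hence the operators $A_0=Y'-X$ and $B_0=X'+Y$ satisfy
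$$[A_0,B_0]=[X',X]+[Y',Y].$$
The right hand side is diagonal, with entries $p_{ij}+q_{ij}-p_{i-1,j}-q_{i,j-1}$, where terms with a negative index are omitted. We have $p_{ij}+q_{ij}=1/k$, and for $k\ge2$ also $p_{i-1,j}+q_{i,j-1}=1/k$. Thus $[A_0,B_0]=P$. The relations with $E_m$ are evident.

Finally, both $(k+1)^\sigma x_{ij}$ and $(k+1)^{1-\sigma}y_{ij}$ equal $(k/(k+1))^{\sigma i+(1-\sigma)j}$, which lies in $[\frac13,1]$. Also $p_{ij},q_{ij}\le1/(k+1)$. Therefore the weights of $X$ and $Y'$ are at most $(k+1)^{-\sigma}$ and $3(k+1)^{-\sigma}$, and those of $Y$ and $X'$ are at most $(k+1)^{\sigma-1}$ and $3(k+1)^{\sigma-1}$. The norm bounds follow.
\end{proof}

The exponent $2$ in our theorems comes from the next estimate.

\begin{lem}\label{Lem:tensor}
Let $x$ be $\tau$-measurable with $Q(t;x)<\infty$. In $B(K)\bar\otimes\M$, with the trace ${\rm Tr}\otimes\tau$, we have $\mu(t;D\otimes x)\le Q(t;x)$.
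\end{lem}
\begin{proof}
For $\lambda>0$ the trace of $\chi_{(\lambda,\infty)}(|D\otimes x|)$ equals
\begin{equation}\label{eq:count}
\sum_{k\ge1}k\,\tau(\chi_{(k\lambda,\infty)}(|x|))=\int_0^\infty\sum_{1\le k<\mu(s;x)/\lambda}k\;ds\le\frac1{\lambda^2}\int_{\{\mu(\cdot\,;x)>\lambda\}}\mu(s;x)^2\,ds.
\end{equation}
We may assume $x\ne0$ and take $\lambda=Q(t;x)$. Then $\lambda\ge\mu(t;x)$, so the last integral is taken over a subset of $(0,t)$. The right hand side is therefore at most $t$.
\end{proof}

\subsection{Compact operators with a large kernel}

\begin{prop}\label{Prop:kernel}
Let $T$ be a compact operator on a separable Hilbert space such that $T$ and $T^*$ vanish on a common infinite-dimensional subspace. Then the conclusion of Theorem \ref{MainI} holds with $C=7$.
\end{prop}
\begin{proof}
Up to unitary equivalence $T=P\otimes T_0$, where $T_0$ has the same singular values as $T$. We construct operators $T_m,\alpha_m,\beta_m$, $m\in\ZZ$, with
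\begin{equation}\label{eq:chain}
\beta_m\alpha_m=T_m=\alpha_{m-1}\beta_{m-1}
\end{equation}
by iterating Aluthge transforms in both directions. Let $T_m=U_m|T_m|$ be the polar decomposition, and agree that $|T_m|^0=1$. Put
\begin{align*}
\alpha_m&=|T_m|^\sigma,&\beta_m&=U_m|T_m|^{1-\sigma},&T_{m+1}&=\alpha_m\beta_m&&(m\ge0),\\
\alpha_{m-1}&=U_m|T_m|^\sigma,&\beta_{m-1}&=|T_m|^{1-\sigma},&T_{m-1}&=\beta_{m-1}\alpha_{m-1}&&(m\le0).
\end{align*}
By Horn's inequality and induction, $\prod_{i\le j}\mu_i(T_m)\le\prod_{i\le j}\mu_i(T)$ for all $m$ and $j$. Hence, with $\nu_j=(\mu_1(T)\cdots\mu_j(T))^{1/j}$,
$$\mu_j(\alpha_m)\le\nu_j^\sigma,\qquad\mu_j(\beta_m)\le\nu_j^{1-\sigma}.$$
Let $\alpha=\sum_mE_m\otimes\alpha_m$ and $\beta=\sum_mE_m\otimes\beta_m$. Using Lemma \ref{Lem:pair}, define
$$A=(A_0\otimes1)\alpha,\qquad B=\beta(B_0\otimes1).$$
By \eqref{eq:chain}, $[A,B]=\sum_m[A_0,B_0]E_m\otimes T_m=P\otimes T_0$.

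Let $N=\diag(\nu_j)$. Carleman's inequality gives $Q_n(N)\le\sqrt3\,Q_n(T)$. The operator $(D^\sigma\otimes1)\alpha$ is the direct sum of the operators $(i+j+1)^{-\sigma}\alpha_{i-j}$, so its singular values are dominated by those of $(D\otimes N)^\sigma$. Applying Lemma \ref{Lem:tensor} and letting $t\uparrow n$, we get
$$\mu_n(A)\le4\mu_n(D\otimes N)^\sigma\le4Q_n(N)^\sigma\le7Q_n(T)^\sigma.$$
The estimate for $B=\beta(D^{1-\sigma}\otimes1)(D^{\sigma-1}B_0\otimes1)$ is obtained in the same way.
\end{proof}

\subsection{Commutators modulo bounded operators}

\begin{prop}\label{Prop:modbounded}
Let $\N$ be a ${\rm II}_1$ factor and $x\in L_2(\N)$. There are $a\in\N$ and a measurable operator $g$ such that
$$\|a\|\le4,\qquad\mu(t;g)\le4Q(t;x)\quad(0<t\le1),\qquad\|x-[a,g]\|\le50\|x\|_2.$$
\end{prop}
\begin{proof}
Assume $x\neq0$. Take $\sigma=0$ in Lemma \ref{Lem:pair}, so that $\|A_0\|\le4$ and $B_0=WD=DW'$ with $\|W\|,\|W'\|\le4$. In the factor $B(K)\bar\otimes\N$ put $\tilde A=A_0\otimes1$ and $\tilde B=(W\otimes1)(D\otimes x)$. Then
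$$\tilde B=(D\otimes x)(W'\otimes1),\qquad[\tilde A,\tilde B]=P\otimes x.$$
These identities are clear for bounded $x$. They extend to $x\in L_2$ because, by Lemma \ref{Lem:tensor}, the map $x\mapsto D\otimes x$ is continuous from $L_2$ to the measure topology.

Let $L=\sqrt2\|x\|_2$, and let $P_k$ be the eigenprojection of $D$ for $1/k$. Define
$$e_k=\chi_{(kL,\infty)}(|x|)\vee\chi_{(kL,\infty)}(|x^*|),\qquad\Pi=\sum_{k\ge1}P_k\otimes e_k.$$
By \eqref{eq:count} the trace of $\Pi$ is at most $2\|x\|_2^2/L^2=1$. The operators $(D\otimes x)(1-\Pi)$ and $(1-\Pi)(D\otimes x)$ have norm at most $L$. Hence $\tilde B(1-\Pi)$ and $(1-\Pi)\tilde B$ have norm at most $4L$. Now
$$[\Pi\tilde A\Pi,\Pi\tilde B\Pi]=P\otimes e_1xe_1-\Pi\tilde A(1-\Pi)\tilde B\Pi+\Pi\tilde B(1-\Pi)\tilde A\Pi,$$
and each of the last two terms has norm at most $16L$.

Comparing traces, we find a partial isometry $V$ with $V^*V=\Pi$, $VV^*\le P\otimes1$ and $V(P\otimes e_1)=P\otimes e_1$. Identify $P\otimes\N$ with $\N$ and set $a=V\tilde AV^*$, $g=V\tilde BV^*$. Then $\|[a,g]-e_1xe_1\|\le32L$, while $\|x-e_1xe_1\|\le2L$. This gives the last estimate, and Lemma \ref{Lem:tensor} gives the bound for $\mu(t;g)$.
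\end{proof}

\section{Theorem \ref{MainI} for arbitrary compact operators}\label{Sec:Compact}

\subsection{Creating a zero corner}

\begin{lem}\label{Lem:corner}
Let $T$ be a compact operator of infinite rank, and let $\epsilon_1\ge\epsilon_2\ge\dots$ be positive numbers. There are an invertible operator $S$ with $\|S\|,\|S^{-1}\|\le3$ and an orthonormal family $\{y_j\}_{j\ge1}\cup\{z_n\}_{n\ge1}$ such that $T'=STS^{-1}$ has the following properties:
\begin{enumerate}[(a)]
\item $T'z_n$ and $T'^*z_n$ lie in the span of the vectors $y_j$;
\item $\langle T'y_j,y_j\rangle=0$ and $\|T'y_j\|+\|T'^*y_j\|\le\epsilon_j$.
\end{enumerate}
\end{lem}
\begin{proof}
The compression of $T$ to a subspace of finite codimension is nonzero and compact. Hence we can choose orthonormal vectors $v_1,w_1,v_2,w_2,\dots$, each orthogonal to the images of the preceding ones under $T$ and $T^*$, such that
$$\lambda_n=\langle Tv_n,v_n\rangle\ne0,\qquad\lambda_n'=\langle Tw_n,w_n\rangle,\qquad|\lambda_n'|\le|\lambda_n|/10.$$
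Let $S$ act by the matrix $\left(\begin{smallmatrix}1&-2\\0&1\end{smallmatrix}\right)$ on each $L_n={\rm span}\{v_n,w_n\}$, and as the identity on the orthogonal complement of these subspaces. The compression of $T'$ to $\bigoplus_nL_n$ is block diagonal, with blocks
$$\begin{pmatrix}\lambda_n&2(\lambda_n-\lambda_n')\\0&\lambda_n'\end{pmatrix}.$$
The numerical range of such a block contains the disc with centre $(\lambda_n+\lambda_n')/2$ and radius $|\lambda_n-\lambda_n'|$. It is therefore a neighbourhood of $0$. We claim that
\begin{itemize}
\item[$(*)$] the numerical range of the compression of $T'$ to any subspace of finite codimension is a neighbourhood of $0$.
\end{itemize}
Indeed, let the codimension be $d$. For all sufficiently small $\lambda$, each of $L_1,\dots,L_{d+1}$ contains a unit vector $\xi$ with $\langle T'\xi,\xi\rangle=\lambda$. The compression of $T'$ to the span of these $d+1$ vectors is the scalar $\lambda$, and this span meets the given subspace nontrivially.

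We now construct mutually orthogonal subspaces $\CC z_n\oplus Y_n$ with $1\le\dim Y_n\le3$. Suppose that the first $n-1$ of them have been chosen. Take a finite-dimensional subspace $F$ which contains them and satisfies
$$\|T'\xi\|+\|T'^*\xi\|\le\epsilon_{3n}\|\xi\|,\qquad\xi\perp F.$$
By $(*)$ and convexity, there are a finite-dimensional subspace $L\perp F$ and a number $\rho>0$ such that the numerical range of the compression of $T'$ to $L$ contains $\{|\lambda|\le\rho\}$. Next take a finite-dimensional subspace $F'\supseteq F+L$ such that $\|T'\xi\|\le\frac\rho2\|\xi\|$ for $\xi\perp F'$. By $(*)$ there is a unit vector
$$z_n\perp F'+T'F'+T'^*F'\qquad\text{with}\qquad\langle T'z_n,z_n\rangle=0.$$
The space $Y_n'={\rm span}\{T'z_n,T'^*z_n\}$ is orthogonal to $z_n$ and to $F'$. So the compression of $T'$ to $Y_n'$ has trace $\lambda$ with $|\lambda|\le\rho$. Choose a unit vector $v\in L$ with $\langle T'v,v\rangle=-\lambda$, and put $Y_n=Y_n'\oplus\CC v$. Then $z_n\perp Y_n$, and $\CC z_n\oplus Y_n$ is orthogonal to $F$.

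The compression of $T'$ to $Y_n$ has trace zero, so it has zero diagonal in some orthonormal basis of $Y_n$. List these bases one after another as $y_1,y_2,\dots$. The vectors taken from $Y_n$ have indices at most $3n$, so (b) holds. Property (a) holds by construction.
\end{proof}

\subsection{A uniform resolvent bound}
In the next lemma the point $\zeta$ depends on $A$, but the bound does not.

\begin{lem}\label{Lem:resolvent}
Let $A$ be a bounded operator with $\|A\|\le M$ and $\mu_j(A)<r/2$. Then there is $\zeta\in\CC$ with $|\zeta|=r$ such that $A-\zeta$ is invertible and
$$\|(A-\zeta)^{-1}\|\le\frac2r\Big(2+\frac{2M}r\Big)^{2j}.$$
\end{lem}
\begin{proof}
Write $A=E+F$ with $\|E\|\le r/2$ and $\rank F<j$. For $|\zeta|>r/2$ we have
$$A-\zeta=(E-\zeta)(1+G(\zeta)),\qquad G(\zeta)=(E-\zeta)^{-1}F.$$
The function $\det(1+G(\zeta))$ is holomorphic there and tends to $1$ at infinity. By the maximum principle, $|\det(1+G(\zeta))|\ge1$ for some $\zeta$ with $|\zeta|=r$. At this point $\|(E-\zeta)^{-1}\|\le2/r$ and $\|1+G(\zeta)\|\le2+2M/r$.

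The operator $1+G(\zeta)$ is the identity on the orthogonal complement of a reducing subspace of dimension at most $2j$. On that subspace the product of its singular values is at least $1$. Hence the smallest of them is at least $(2+2M/r)^{-2j}$.
\end{proof}

\subsection{Completing the proof of Theorem \ref{MainI}}
Operators of finite rank are covered by Proposition \ref{Prop:kernel}, so let $T$ have infinite rank. Write $Q_j=Q_j(T)$ and put
$$s_j=63\,Q_j^\sigma,\qquad r_j=(2+1/j)s_j,\qquad R_j=\max\Big\{\frac2{r_j}\Big(2+\frac{2s_1}{r_j}\Big)^{2j},\ \frac1{r_{j-1}-r_j}\Big\}.$$
The sequence $(r_j)$ is strictly decreasing, and the second entry of the maximum is omitted for $j=1$. These numbers depend only on $T$ and $\sigma$. Choose a nonincreasing positive sequence $(\epsilon_j)$ with
$$R_j\epsilon_j\le2^{-j}Q_j^{1-\sigma},$$
and apply Lemma \ref{Lem:corner}.

Let $p_j$ be the projection onto $\CC y_j$ and let $\Pi_j=1-\sum_{i\ge j}p_i$. The compression of $T'$ to the range of $\Pi_1$ vanishes on all $z_n$, and so does its adjoint. Its singular values are at most $9\mu_n(T)$. By Proposition \ref{Prop:kernel}, there are operators $A',B'$ on the range of $\Pi_1$ with
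$$\Pi_1T'\Pi_1=[A',B'],\qquad\mu_n(A')\le s_n,\qquad\mu_n(B')\le63\,Q_n^{1-\sigma}.$$
We extend them by zero. For each $j$, Lemma \ref{Lem:resolvent} applied to $A'$ on the range of $\Pi_1$, with $M=s_1$ and $r=r_j$, gives a point $\zeta_j$ with $|\zeta_j|=r_j$. Define
$$A=A'+\sum_j\zeta_jp_j.$$
The operator $A$ commutes with $\Pi_j$. Since $|\zeta_i-\zeta_j|\ge r_{j-1}-r_j$ for $i<j$, the restriction of $A-\zeta_j$ to the range of $\Pi_j$ has an inverse $Z_j$ with $\|Z_j\|\le R_j$. Put
$$B_j=Z_j\Pi_jT'p_j-p_jT'\Pi_jZ_j,$$
where $Z_j$ is also extended by zero. Then $\rank B_j\le2$ and $\|B_j\|\le R_j\epsilon_j\le2^{-j}Q_j^{1-\sigma}$. As $p_jT'p_j=0$, we have
$$[A,B_j]=\Pi_jT'p_j+p_jT'\Pi_j=\Pi_{j+1}T'\Pi_{j+1}-\Pi_jT'\Pi_j.$$
The series $B=B'+\sum_jB_j$ converges in norm, and $\Pi_jT'\Pi_j\to T'$. Hence $[A,B]=T'$. Moreover,
$$\mu_{2n-1}(A)\le s_n+r_n\le252\,Q_n^\sigma,\qquad\mu_{3n-2}(B)\le\mu_n(B')+\sum_{j\ge n}\|B_j\|\le65\,Q_n^{1-\sigma}.$$
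Since $Q_n\le\sqrt3\,Q_{3n}$, the operators $S^{-1}AS$ and $S^{-1}BS$ satisfy the estimates of Theorem \ref{MainI}, and their commutator is $T$. \qed

\medskip
For $p>2$, Hardy's inequality in $\ell_{p/2}$ gives $\|(Q_n(T))\|_{\ell_p}\le(p/(p-2))^{1/2}\|T\|_p$. Taking $\sigma=p/q$, we see that every $T\in\Sch_p$ is a commutator of an operator in $\Sch_q$ and an operator in $\Sch_r$. The reverse inclusion is H\"older's inequality. This proves the ``if'' part of Corollary \ref{MainSchatten}.

More generally, let $\mathcal I$ be an ideal of compact operators which contains $\diag(Q_n(T))$ whenever it contains $T$. Then every element of $\mathcal I$ is a commutator of two elements of $\mathcal I^{1/2}$ (take $\sigma=\frac12$). It is also of the form $ugu^{-1}-g$ with $u$ invertible and $g\in\mathcal I$ (take $\sigma=0$ and use \eqref{eq:cob}).

\section{Theorem \ref{MainII} for operators of large $L_1$-norm}\label{Sec:Large}

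In this section and the next, $\M$ is a ${\rm II}_1$ factor, $0\le\theta<\frac12$, and $\phi$ is admissible.

\begin{prop}\label{Prop:large}
Let $\delta>0$. Suppose that $\tau(f)=0$, $\|f\|_\phi<\infty$ and $\|f\|_1\ge\delta\|f\|_\phi$. Then $f=[a,g]$ with $\|a\|\le1$ and $\|g\|_\phi\le C\|f\|_\phi$, where $C$ depends only on $\theta$ and $\delta$.
\end{prop}
\begin{proof}
We may assume $\|f\|_\phi=1$. The letter $C$ will denote various constants depending only on $\theta$ and $\delta$.

1. \emph{An invertible off-diagonal entry.} Multiplying $f$ by $\sqrt{-1}$ if necessary, we may assume that $h={\rm Re}f$ satisfies $\|h\|_1\ge\delta/2$. Since $\tau(h)=0$, we have $\tau(h_\pm)\ge\delta/4$. By Lemma \ref{Lem:norms}(a), $\|h\|_2\le C_0$. For $r_\pm=\chi_{(\delta/8,\infty)}(\pm h)$ the Cauchy--Schwarz inequality gives
$$\frac\delta4\le\frac\delta8+C_0\tau(r_\pm)^{1/2}.$$
So there is an integer $n\ge11$, depending only on $\theta$ and $\delta$, with $\tau(r_\pm)\ge4/n$. By Lemma \ref{Lem:cut} there is a projection $e$ of trace $1/n$ with $\|f-efe\|\le2\phi(1/(2n))\le C$.

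Choose a projection $e_+\le r_+$ of trace $1/n$ orthogonal to $e$. Then choose $e_-\le r_-$ of trace $1/n$ orthogonal to $e$, $l(fe_+)$ and $l(f^*e_+)$. This is possible because each of these three projections has trace at most $1/n$. Thus $e_-fe_+=e_+fe_-=0$. Let $v$ be a partial isometry with $v^*v=e_+$ and $vv^*=e_-$, and set
$$v_1=\frac{e_++v}{\sqrt2},\qquad v_2=\frac{e_+-v}{\sqrt2}.$$
Add $v_3,\dots,v_n$ so that $v_i^*v_j=\delta_{ij}e_+$, $\sum_iv_iv_i^*=1$ and $v_nv_n^*=e$. We regard $f$ as the $n\times n$ matrix with entries $f_{ij}=v_i^*fv_j$ over $\N=e_+\M e_+$. All entries except $f_{nn}$ are bounded by $C$. The entry
$$f_{21}=\tfrac12(e_+fe_+-v^*fv)$$
has real part at least $\delta/8$. Hence it is invertible in $\N$, and $\|f_{21}^{-1}\|\le8/\delta$.

2. \emph{Normalizing the first column.} Let $S_1$ be the identity matrix with its second column replaced by
$$\big(0,\ f_{21}^{-1},\ (1-f_{31})f_{21}^{-1},\ \dots,\ (1-f_{n1})f_{21}^{-1}\big).$$
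Its inverse is the identity matrix with second column $(0,f_{21},f_{31}-1,\dots,f_{n1}-1)$. So $\|S_1^{\pm1}\|\le C$. The matrix $f'=S_1fS_1^{-1}$ has trace zero, and $f'_{j1}=1$ for all $j\ge2$. Since $S_1e=e$, only the last row of $S_1(efe)S_1^{-1}$ can be nonzero. Therefore $\|f'_{jj}\|\le C$ for $j<n$.

3. \emph{Prescribing the diagonal.} By Lemma \ref{Lem:norms}(b), $\|f'_{nn}\|_{\phi,e_+}\le C$. Proposition \ref{Prop:modbounded} and Lemma \ref{Lem:norms}(a) give, after rescaling, a commutator $d_n=[a_n,g_n]$ over $\N$ with
$$\|a_n\|\le1,\qquad\|g_n\|_{\phi,e_+}\le C,\qquad\|f'_{nn}-d_n\|\le C.$$
The operator $y=\sum_jf'_{jj}-d_n$ is bounded by $C$. Its trace is zero, because $g_n\in L_1$ and so $\tau(d_n)=0$. By Theorem \ref{Thm:FH}, and since $n\ge11$, we can write $y=d_1+\dots+d_{n-1}$, where $d_j=[a_j,g_j]$, $\|a_j\|\le1$ and $\|g_j\|\le C$.

Put $x_j=f'_{jj}-d_j$ for $j\ge2$, so that $\|x_j\|\le C$. Let $S_2$ be the identity matrix with its first row replaced by $(1,x_2,\dots,x_n)$. Its inverse has first row $(1,-x_2,\dots,-x_n)$. The matrix $f''=S_2f'S_2^{-1}$ satisfies
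$$f''_{jj}=f'_{jj}-x_j=d_j\quad(j\ge2),\qquad f''_{11}=f'_{11}+\sum_{j\ge2}x_j=d_1.$$

4. \emph{The off-diagonal entries.} Apply Lemma \ref{Lem:Sylvester} to $f''$, the projections $v_jv_j^*$ and the contractions $v_ja_jv_j^*$. It gives a contraction $a''$ and an operator $h''$ such that
$$f''=[a'',g''],\qquad g''=h''+\rho_n^{-1}\sum_jv_jg_jv_j^*.$$
By Lemma \ref{Lem:norms}(c), $\|g''\|_\phi\le C$. It remains to conjugate by $(S_2S_1)^{-1}$ and to rescale the two factors.
\end{proof}

\section{Completing the proof of Theorem \ref{MainII}(i)}\label{Sec:Complete}

An operator of small $L_1$-norm is essentially supported on a small projection. We spread it over $r$ diagonal blocks of trace zero. This reduces its norm by a factor of order $r^{\theta-1}$, whereas reassembling the blocks by Lemma \ref{Lem:Sylvester} costs a factor of order $r^{1/2}$.

\begin{lem}\label{Lem:small}
Let $r\ge2$ be an integer. Suppose that $\tau(f)=0$, $\|f\|_\phi<\infty$ and $\|f\|_1\le\|f\|_\phi/(2r^2)$. Then there are projections $q_1,\dots,q_r$ of trace $1/r$, with sum $1$, such that
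$$\tau(q_kfq_k)=0,\qquad\|q_kfq_k\|_{\phi,q_k}\le3r^{\theta-1}\|f\|_\phi.$$
\end{lem}
\begin{proof}
Assume $\|f\|_\phi=1$. Then $\mu(1/(2r);f)\le2r\|f\|_1\le1/r$. By Lemma \ref{Lem:cut} there is a projection $e$ of trace $1/r$ with $\|f-efe\|\le2/r$. Choose $v_0=e,v_1,\dots,v_{r-1}$ with $v_j^*v_l=\delta_{jl}e$ and $\sum_jv_jv_j^*=1$, and put $f_{jl}=v_j^*fv_l$.

On the projections $p$ of a diffuse abelian von Neumann subalgebra of $e\M e$, the map $p\mapsto(\tau(f_{jl}p))_{j,l}$ is a nonatomic measure with values in $\CC^{r^2}$. By Lyapunov's convexity theorem, $e=p_1+\dots+p_r$ for some projections on which this measure takes equal values. Let $\omega$ be a primitive $r$-th root of unity and let $w=\sum_m\omega^mp_m$. Then $w$ is a unitary of $e\M e$, and $\tau(f_{jl}w^{l-j})=0$ for $j\ne l$. Define
$$u_k=\frac1{\sqrt r}\sum_{j=0}^{r-1}\omega^{jk}v_jw^j,\qquad q_k=u_ku_k^*,\qquad k=1,\dots,r.$$
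Since $u_k^*u_{k'}=\delta_{kk'}e$, the projections $q_k$ have trace $1/r$ and sum $1$. Furthermore,
$$\tau(u_k^*fu_k)=\frac1r\sum_{j,l}\omega^{(l-j)k}\tau(f_{jl}w^{l-j})=\frac1r\sum_j\tau(f_{jj})=0.$$
Finally, $eu_k=e/\sqrt r$, and hence $u_k^*fu_k=\frac1refe+u_k^*(f-efe)u_k$. By Lemma \ref{Lem:norms}(b),
$$\|q_kfq_k\|_{\phi,q_k}=\|u_k^*fu_k\|_{\phi,e}\le r^{\theta-1}+\frac2r\le3r^{\theta-1}.\qedhere$$
\end{proof}

We can now prove the pointwise form of Theorem \ref{MainII}(i).

\begin{Thm}\label{Thm:pointwise}
Let $\M$ be a ${\rm II}_1$ factor and let $0\le\theta<\frac12$. Suppose that $f\in L_1(\M)$, $\tau(f)=0$, and that
$$\Phi(t)=\sup_{0<s\le t}(s/t)^\theta\mu(s;f)$$
is finite. Then $f=[a,g]$, where $\|a\|\le1$ and $\mu(t;g)\le C_\theta\Phi(t)$ for $0<t\le1$. The constant $C_\theta$ depends only on $\theta$.
\end{Thm}
\begin{proof}
The function $t^\theta\Phi(t)$ is nondecreasing, and $\Phi(t)=\sup_{0<v\le1}v^\theta\mu(vt;f)$ is nonincreasing. We may assume $f\neq0$ and rescale so that $\Phi(1)=1$. Then $\phi=\Phi$ is admissible and $\|f\|_\phi\le2$. Since $\theta<\frac12$, we can fix $r=r(\theta)$ so large that
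$$\kappa:=3r^{\theta-1}\le\rho/2,\qquad\text{where }\rho=\rho_r=\frac1{16\sqrt r}.$$
Put $\delta=1/(2r^2)$. For a projection $q$ write $f_q=qfq$.

We define finite families $\mathcal Q_0,\mathcal Q_1,\dots$, each consisting of mutually orthogonal projections, such that
$$\tau(f_q)=0,\qquad\|f_q\|_{\phi,q}\le2\kappa^N\qquad\text{for }q\in\mathcal Q_N.$$
Let $\mathcal Q_0=\{1\}$. Call $q\in\mathcal Q_N$ \emph{terminal} if $\|f_q\|_{1,q}\ge\delta\|f_q\|_{\phi,q}$. In this case Proposition \ref{Prop:large}, applied in $q\M q$, gives a contraction $a_q\in q\M q$ and an operator $h_q$ with
$$[a_q,h_q]=f_q,\qquad\|h_q\|_{\phi,q}\le C\kappa^N.$$
If $q$ is not terminal, Lemma \ref{Lem:small} splits it into projections $q^1,\dots,q^r$. The family $\mathcal Q_{N+1}$ consists of all projections obtained in this way.

There are contractions $a_q\in q\M q$, indexed by the nonterminal projections, such that
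$$a_q=\sum_{i=1}^r(z_iq^i+\rho\,a_{q^i}),$$
where $z_1,\dots,z_r$ are the points fixed before Lemma \ref{Lem:Sylvester}. Indeed, the right hand side defines a map of the product of the unit balls into itself, with Lipschitz constant $\rho<1$ in the supremum metric. For nonterminal $q\in\mathcal Q_N$, Lemma \ref{Lem:Sylvester} now gives $h_q=qh_qq$ with
$$[a_q,h_q]=f_q-\sum_if_{q^i},\qquad\|h_q\|_{\phi,q}\le C\kappa^N.$$

Let $a$ be the contraction attached to the projection $1$. Every $q\in\mathcal Q_N$ commutes with $a$, and $aq-\rho^Na_q$ is a scalar multiple of $q$. Therefore the operators
$$g_N=\rho^{-N}\sum_{q\in\mathcal Q_N}h_q,\qquad F_N=\sum_{q\in\mathcal Q_N}f_q$$
satisfy $[a,g_N]=F_N-F_{N+1}$. By Lemma \ref{Lem:norms}(c), $\|g_N\|_\phi\le2C\,2^{-N}$ and $\|F_N\|_\phi\le4\kappa^N$. Hence $g=\sum_Ng_N$ converges, $\|g\|_\phi\le4C$, and $[a,g]=F_0=f$. Lemma \ref{Lem:norms}(a) completes the proof.
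\end{proof}

Let $E$ be a symmetric Banach function space on $(0,1)$, and let $E(\M)=\{x:\mu(\cdot\,;x)\in E\}$. The lower Boyd index of $E$ exceeds $2$ exactly when, for some $\theta'<\frac12$, the dilations $x\mapsto x(\cdot/k)$, $k\ge1$, have norm $O(k^{\theta'})$ on $E$. For $E=L_p$ this means $p>2$.

\begin{cor}\label{Cor:Boyd}
Suppose that the lower Boyd index of $E$ exceeds $2$. Then every $f\in E(\M)$ with $\tau(f)=0$ can be written as $f=ugu^{-1}-g$, where $u\in\M$, $\|u\|\|u^{-1}\|\le3$ and $\|g\|_E\le C_E\|f\|_E$.
\end{cor}
\begin{proof}
Choose $\theta$ with $\theta'<\theta<\frac12$. We have $\Phi(t)\le\sum_{k\ge0}2^{-k\theta}\mu(2^{-k-1}t;f)$, and so $\|\Phi\|_E\le C\|f\|_E$. Apply Theorem \ref{Thm:pointwise} and \eqref{eq:cob}.
\end{proof}

In particular, Theorem \ref{MainII}(i) is proved.

\section{The range $p\le2$}\label{Sec:Sharp}

\subsection{Brown's inequality}
We need the obstruction from \cite{Brown} in a quantitative form.

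\begin{lem}\label{Lem:Brown}
Let $(\N,\tau)$ be a semifinite von Neumann algebra, let $a,b\in\N$, let $e$ be a projection of finite trace, and let $F\in e\N e$. Suppose that $[a,b]we=Fwe$ for every word $w$ in $a,b$ of length at most $n$, including the empty word. If $2\le q,r\le\infty$, $\frac1q+\frac1r=\frac12$, $a\in L_q$ and $b\in L_r$, then
$$|\tau(F)|^2\sum_{m=0}^n\frac1{m+1}\le4\,\tau(e)\,\|a\|_q^2\,\|b\|_r^2.$$
\end{lem}
\begin{proof}
Let $\Pi_m$ be the supremum of the projections $l(we)$ over all words of length at most $m$. Put $d_m=\Pi_m-\Pi_{m-1}$, with $\Pi_{-1}=0$. Fix $m\le n$. If $w$ has length $m$, then interchanging two adjacent letters changes $we$ by a term $\pm w_1Fw_2e$, whose range lies in that of $\Pi_{m-2}$. Hence $\Pi_m$ is the supremum of $\Pi_{m-1}$ and the projections $l(a^ib^{m-i}e)$, $0\le i\le m$. Consequently
$$\tau(d_m)\le(m+1)\tau(e).$$
We have $[a,b]\Pi_m=F\Pi_m$ and $e\le\Pi_m$. Also $(1-\Pi_m)a\Pi_m=d_{m+1}ad_m$, and likewise for $b$. Since $[\Pi_ma\Pi_m,\Pi_mb\Pi_m]$ has trace zero, it follows that
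$$\tau(F)=\tau(\Pi_m[a,b]\Pi_m)=\tau(d_mad_{m+1}bd_m)-\tau(d_mbd_{m+1}ad_m).$$
By H\"older's inequality,
$$\frac{|\tau(F)|}{\sqrt{(m+1)\tau(e)}}\le\|d_mad_{m+1}\|_q\|d_{m+1}bd_m\|_r+\|d_{m+1}ad_m\|_q\|d_mbd_{m+1}\|_r.$$
The sum $\sum_md_mad_{m+1}$ is the mean of $zV_zaV_z^*$ over $|z|=1$, where $V_z=\sum_mz^md_m$. So the sequence $(\|d_mad_{m+1}\|_q)_m$ has $\ell_q$-norm at most $\|a\|_q$. The other three sequences are estimated in the same way. Taking $\ell_2$-norms over $0\le m\le n$ gives the result.
\end{proof}

Let $p\le2$ in Corollary \ref{MainSchatten}. Then $\Sch_q\subseteq\Sch_{2q/p}$ and $\Sch_r\subseteq\Sch_{2r/p}$. Letting $n\to\infty$ in Lemma \ref{Lem:Brown}, we see that a rank one projection is not a commutator of an operator in $\Sch_q$ and an operator in $\Sch_r$. This completes the proof of the corollary. It also shows that, for $T$ of rank one, the sequence $Q_n(T)=\|T\|n^{-1/2}$ in Theorem \ref{MainI} cannot be replaced by a square summable one.

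\subsection{Completing the proof of Theorem \ref{MainII}(ii)}
We first show that the obstruction survives small perturbations.

\begin{lem}\label{Lem:stable}
For every $R\ge1$ there is $\eta(R)\in(0,1]$ with the following property. Let $\tau$ be a faithful normal finite trace, not necessarily normalized, on a von Neumann algebra $\N$. Let $a,b\in\N$ be contractions with $\tau(b^*b)\le R$, let $e$ be a projection with $\tau(e)\le R$, and let $F\in e\N e$. If $\|[a,b]-F\|\le\eta(R)$, then $|\tau(F)|<1$.
\end{lem}
\begin{proof}
Suppose not. Then there is a sequence of such data $(\N_k,\tau_k,a_k,b_k,e_k,F_k)$ with $\|F_k\|\le3$, $|\tau_k(F_k)|\ge1$ and $\|[a_k,b_k]-F_k\|\to0$. Fix $n$ with $\sum_{m=0}^n\frac1{m+1}>4R^2$. Let $r_k$ be the supremum of the projections $l(we_k)$ over the words $w$ in $a_k,b_k$ of length at most $n+2$. Then $\frac13\le\tau_k(r_k)\le2^{n+3}R$. For these words, $we_k$ does not change when $a_k,b_k$ are replaced by $r_ka_kr_k$ and $r_kb_kr_k$.

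Pass to a tracial ultraproduct of the algebras $(r_k\N_kr_k,\tau_k)$. Let $a,b,e,F$ be the classes of the sequences $r_ka_kr_k$, $r_kb_kr_k$, $e_k$, $F_k$. They satisfy the hypothesis of Lemma \ref{Lem:Brown}, and $\|a\|\le1$, $\|b\|_2^2\le R$, $\tau(e)\le R$, $|\tau(F)|\ge1$. With $q=\infty$ and $r=2$, that lemma contradicts the choice of $n$.
\end{proof}

Now let $1\le p\le2$. Choose recursively $\epsilon_k>0$, with $\epsilon_1\le\frac12$ and $\epsilon_{k+1}\le\epsilon_k/2$, so small that the numbers $t_k=2^{-k}\epsilon_k^{-1/p}$ satisfy
$$1+\sum_{j<k}t_j\le\eta(5^k)\,t_k.$$
Take orthogonal projections $e_k\in\M$ with $\tau(e_k)=\epsilon_k$, and put
$$f=\sum_kt_ke_k-c,\qquad c=\sum_kt_k\epsilon_k\le1.$$
The operator $f$ is self-adjoint, belongs to $L_p(\M)$ and has trace zero.

Suppose that $f$ has a representation as in Theorem \ref{MainII}(ii). Then $f=[a,g]$ with $\|a\|\le1$ and $g\in L_p(\M)$. Fix $k$ and consider the trace $\tau_k=\tau/\epsilon_k$. Write
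$$g/t_k=b+g',\qquad b=(g/t_k)\,\chi_{[0,t_k]}(|g|).$$
We have $\tau_k(|g/t_k|^p)=2^{kp}\|g\|_p^p\le m_k$, where $m_k=4^k\|g\|_p^p$. Since $p\le2$, it follows that $\|b\|\le1$ and $\tau_k(b^*b)\le m_k$. The left and right supports of $g'$ also have $\tau_k$-trace at most $m_k$. Put
$$F=\frac1{t_k}\sum_{j\ge k}t_je_j-[a,g'].$$
Then $[a,b]-F=t_k^{-1}(\sum_{j<k}t_je_j-c)$ has norm at most $\eta(5^k)$. In particular, $F$ is bounded. Moreover, $F\in e\M e$ for a projection $e$ with $\tau_k(e)\le2+4m_k$. Since $g'\in L_1$, the commutator $[a,g']$ has trace zero, and so $\tau_k(F)\ge1$.

For large $k$ we have $2+4m_k\le5^k$, and we obtain a contradiction with Lemma \ref{Lem:stable} for $R=5^k$. The proof of Theorem \ref{MainII} is complete. \qed

\begin{thebibliography}{99}

\bibitem{AR} T. Adams and J. Rosenblatt, \emph{Existence and non-existence of solutions to the coboundary equation for measure preserving systems}, arXiv:1902.09045.

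\bibitem{Anderson} J. Anderson, \emph{Commutators of compact operators}, J. Reine Angew. Math. \textbf{291} (1977), 128--132.

\bibitem{AS} O. Angel and G. Schechtman, \emph{The Hilbert--Schmidt version of the commutator theorem for zero trace matrices}, Bull. Lond. Math. Soc. \textbf{47} (2015), 715--719.

\bibitem{BPW} D. Belti\c{t}\u{a}, S. Patnaik and G. Weiss, \emph{$B(H)$-commutators: a historical survey II and recent advances on commutators of compact operators}, in: The Varied Landscape of Operator Theory, Theta, Bucharest, 2014.

\bibitem{BBS} A. F. Ber, M. J. Borst and F. A. Sukochev, \emph{Full proof of Kwapie\'{n}'s theorem on representing bounded mean zero functions on $[0,1]$}, Studia Math. \textbf{259} (2021); arXiv:1911.13006.

\bibitem{BP} A. Brown and C. Pearcy, \emph{Structure of commutators of operators}, Ann. of Math. \textbf{82} (1965), 112--127.

\bibitem{Brown} L. G. Brown, \emph{Traces of commutators of Schatten--von Neumann class operators}, J. Reine Angew. Math. \textbf{451} (1994), 171--174.

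\bibitem{DFWW} K. Dykema, T. Figiel, G. Weiss and M. Wodzicki, \emph{Commutator structure of operator ideals}, Adv. Math. \textbf{185} (2004), 1--79.

\bibitem{DK} K. Dykema and N. Kalton, \emph{Sums of commutators in ideals and modules of type II factors}, Ann. Inst. Fourier \textbf{55} (2005), 931--971.

\bibitem{FH} T. Fack and P. de la Harpe, \emph{Sommes de commutateurs dans les alg\`ebres de von Neumann finies continues}, Ann. Inst. Fourier \textbf{30} (1980), no. 3, 49--73.

\bibitem{FackKosaki} T. Fack and H. Kosaki, \emph{Generalized $s$-numbers of $\tau$-measurable operators}, Pacific J. Math. \textbf{123} (1986), 269--300.

\bibitem{FigielKalton} T. Figiel and N. Kalton, \emph{Symmetric linear functionals on function spaces}, in: Function Spaces, Interpolation Theory and Related Topics (Lund, 2000), de Gruyter, Berlin, 2002, 311--332.

\bibitem{Fillmore} P. A. Fillmore, \emph{On similarity and the diagonal of a matrix}, Amer. Math. Monthly \textbf{76} (1969), 167--169.

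\bibitem{GK} I. C. Gohberg and M. G. Krein, \emph{Introduction to the Theory of Linear Nonselfadjoint Operators}, Amer. Math. Soc., Providence, 1969.

\bibitem{JOS} W. B. Johnson, N. Ozawa and G. Schechtman, \emph{A quantitative version of the commutator theorem for zero trace matrices}, Proc. Natl. Acad. Sci. USA \textbf{110} (2013), 19251--19255.

\bibitem{Kwapien} S. Kwapie\'{n}, \emph{Linear functionals invariant under measure preserving transformations}, Math. Nachr. \textbf{119} (1984), 175--179.

\bibitem{Liu} Z. Liu, \emph{Every compact operator is a commutator of compact operators}, preprint, 2026.

\bibitem{LSZ} S. Lord, F. Sukochev and D. Zanin, \emph{Singular Traces: Theory and Applications}, de Gruyter, Berlin, 2013.

\bibitem{PT} C. Pearcy and D. Topping, \emph{On commutators in ideals of compact operators}, Michigan Math. J. \textbf{18} (1971), 247--252.

\bibitem{SWZ} H. Shen, J. Wang and L. Zhi, \emph{A dimension-independent commutator bound for complex traceless matrices}, preprint, 2026.

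\bibitem{TW} A. Thom and J. Wang, \emph{Commutators in continuous regular rings}, arXiv:2609.23510.

\bibitem{Wang} J. Wang, \emph{A uniform commutator bound in finite von Neumann algebras}, arXiv:2609.16932.

\bibitem{WFY} S. Wen, J. Fang and Z. Yao, \emph{A stronger version of Dixmier's averaging theorem and some applications}, J. Funct. Anal. \textbf{287} (2024).

\end{thebibliography}

\end{document}
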